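# Algebraicity of all critical values of symmetric power L-functions, including those of elliptic curves

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Bouganis and Jin [BJ] express critical values of standard L-functions, in the range of absolute convergence, through a Petersson norm. Results of this kind are steps towards Deligne's conjecture [De]. That conjecture asks for the period of the motive itself, at every critical point including the centre. Its basic test case, worked out in [De, §7], is the family of symmetric powers of a modular form. We prove the predicted algebraicity for this whole family.

Let $f$ be a newform of weight $k\ge2$ and nebentypus $\omega$. Let $u^\pm$ be its Shimura periods [Sh], so that $L(m,f\otimes\chi)\in\overline{\mathbb Q}\,\pi^m u^{(-1)^m\chi(-1)}$ for $0<m<k$.

**Theorem A.** *Let $n\ge1$, let $\chi$ be a Dirichlet character, and let $m$ be critical for $L(s,\mathrm{Sym}^nf\otimes\chi)$. Put $\varepsilon=(-1)^m\chi(-1)$. Then $L(m,\mathrm{Sym}^nf\otimes\chi)$ is an algebraic multiple of Deligne's period*

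$$\begin{cases}\pi^{(l+1)m-(k-1)l(l+1)/2}\,(u^+u^-)^{l(l+1)/2}\,(u^\varepsilon)^{l+1},& n=2l+1,\\ \pi^{(l+1)m-(k-1)l(l+1)/2}\,(u^+u^-)^{l(l+1)/2},& n=2l,\ \varepsilon=+1,\\ \pi^{lm-(k-1)l(l-1)/2}\,(u^+u^-)^{l(l+1)/2},& n=2l,\ \varepsilon=-1.\end{cases}$$

**Corollary.** *Let $E/\mathbb Q$ be any elliptic curve, with real and imaginary periods $\Omega_+,\Omega_-$. Then*

$$L(\mathrm{Sym}^{2l+1}E,l+1)\in\overline{\mathbb Q}\cdot(\Omega_+\Omega_-/\pi)^{l(l+1)/2}\,\Omega_{(-1)^l}^{\,l+1}\qquad(l\ge0),$$

$$L(\mathrm{Sym}^{2l}E,l+1)\in\overline{\mathbb Q}\cdot(\Omega_+\Omega_-/\pi)^{l(l+1)/2}\,\pi^{l+1}\qquad(l\text{ odd}).$$

**Previous results.** The case $n=1$ is classical, and $n=2$ is due to Zagier and Sturm. After work of Garrett–Harris, Morimoto and others for $n\le6$, Shih-Yu Chen [Ch] proved Deligne's conjecture for all $n$ when $k\ge5$. He also proved it for $n=3,4$ when $k\ge3$; see the history in [Ch]. To my knowledge, Theorem A for non-CM forms was open for $k=2$, $n\ge4$ and for $k\in\{3,4\}$, $n\ge5$.

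Chen's main tool is a cross-ratio formula for Rankin–Selberg L-values. It needs widely spaced Hodge numbers, so that non-central critical points are available, and this excludes elliptic curves. Theorem B below is a cross-ratio formula that requires no spacing at the central point.

**What is not proved.** As in [BJ], all statements are modulo $\overline{\mathbb Q}^\times$. I do not prove the Galois-equivariant form of the conjecture, which Chen obtains for $k\geq 5$.

**Method.** The plan of combining a cross-ratio formula, the Clebsch–Gordan rule and comparison with CM forms is Chen's. There are three new ingredients:

- simultaneous non-vanishing of central values (§3);
- automorphy of certain tensor products with $f$, for $f$ of any level (§4; level one is treated in [ADP]);
- algebraicity of the Rankin–Selberg period of two Eisenstein classes (§5).

## 2. Notation and the cross-ratio theorem

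From now on L-functions have centre $1/2$ and omit the gamma factors. We write $a\sim b$ if $a/b\in\overline{\mathbb Q}^\times$. Let $K$ be an imaginary quadratic field. Except in §4, $F$ is $\mathbb Q$ or $K$. Base change to $K$ is written $A_K$, and automorphic induction from $K$ is written $\mathrm{AI}$.

An isobaric sum $A$ of unitary cuspidal representations over $F$ is **regular** if:

- each summand is essentially self-dual (over $K$, essentially conjugate self-dual);
- its archimedean parameter restricts on $\mathbb C^\times$ to $\bigoplus(z/\bar z)^x$, where the **weights** $x\in\frac12\mathbb Z$ are distinct and congruent modulo $\mathbb Z$.

Regular representations are everywhere tempered, have finite part defined over $\overline{\mathbb Q}$, and have Galois representations [Ca, Cl, BGGT]. Over $\mathbb Q$ the weights are symmetric about $0$. If $\dim A$ is odd, the parameter contains one character of $\mathbb R^\times$, and we write $\mathrm{sgn}(A)$ for its value at $-1$.

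Let $s\in\frac12\mathbb Z$ with $s\ge\frac12$. A pair $(A,B)$ of regular representations is **admissible at $s$** if:

- $x+y\in s+\mathbb Z$ and $|x+y|\ge s$ for all weights $x$ of $A$ and $y$ of $B$;
- distinct weights of $A$ differ by at least $2s$, and likewise for $B$;
- $\dim A+\dim B$ is odd when $F=\mathbb Q$.

The first condition says that $s$ is critical. The second is empty for $s=\frac12$. For $s\ge1$ the value $L(s,A\times B)$ is finite and nonzero, by Jacquet–Shalika and Shahidi.

**Theorem B.** *Let $A,A',B,B'$ be regular, with $A_\infty\cong A'_\infty$ and $B_\infty\cong B'_\infty$, and let $(A,B)$ be admissible at $s$. If the four values are nonzero, then*

$$L(s,A\times B)\,L(s,A'\times B')\sim L(s,A\times B')\,L(s,A'\times B).$$

## 3. Non-vanishing of central values

**Proposition 3.1.** *For $n\ge2$ there is a constant $M_0(n)$ with the following property. Let $M\ge M_0(n)$ be an integer and $E$ a number field. Let $A_1,\dots,A_r$ be everywhere tempered unitary cuspidal representations over $\mathbb Q$, of total dimension at most $n$. Then there are an even Dirichlet character $\xi$ and a self-dual cuspidal representation $\tau$ of $\mathrm{GL}_{2n+1}(\mathbb A_{\mathbb Q})$, with trivial central character, such that:*

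*(a) the weights of $\tau$ are $M\cdot\{-n,\dots,n\}$;*

*(b) $\tau$ is unramified outside $2$ and one prime $q$, which splits completely in $E$. Its parameter at $q$ is $\mathrm{Ind}\,\theta\oplus\eta$. Here $\eta$ is the unramified quadratic character, $\mathrm{Ind}\,\theta$ is irreducible of dimension $2n$, and $\theta$ is a tame character whose order is a prime unramified in $E$;*

*(c) $L(\frac12,\tau\times A_i\otimes\xi)\ne0$ for every $i$.*

*Proof.* Remove repetitions and add Dirichlet characters, so that the $A_i$ are distinct and of total dimension $n$. Twist them by an even $\xi$, highly ramified at a new prime, so that $A_i\not\cong A_j^\vee$ for all $i,j$. Put $A=\boxplus A_i$ and $G=\mathrm{Sp}_{2n}$.

Let $\mathcal W$ be the Weil representation, with theta functions $\Theta_\Phi(g)=\sum_{x\in\mathbb Q^n}\mathcal W(g)\Phi(x)$. Let $I(z)$ be the representation of the metaplectic group induced from $A|\det|^z$ on the Siegel parabolic, with Weil factor inverse to that of $\mathcal W$. Its Eisenstein series $\mathcal E(g,\phi,z)$ is holomorphic at $z=0$, which lies on the unitary axis. Put $I=I(0)$.

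For a cusp form $\varphi$ in a cuspidal representation $\sigma$ of $G(\mathbb A)$, the integral of [GPR, Part B] and [GRS] vanishes unless $\sigma$ is globally generic. In that case, for factorizable data,

$$\int_{G(\mathbb Q)\backslash G(\mathbb A)}\varphi\,\Theta_\Phi\,\mathcal E(\cdot,\phi,z)=\frac{L^S(z+\frac12,\sigma\times A)}{L^S(2z+1,A,\mathrm{Sym}^2)}\prod_{v\in S}Z_v(z).\tag{3.1}$$

The unfolding uses the cuspidality of $\varphi$ only. The factor $Z_v$ is the integral over $U\backslash G$ of the product of the Whittaker function of $\varphi$, the function $\mathcal W(g)\Phi(0,\dots,0,1)$, and the Whittaker section of $I(z)$. Here $U$ is the maximal unipotent subgroup.

*Local test functions.* The Siegel parabolic has an open orbit on $\mathbb Q_v^n$, and the stabilizer in its Levi subgroup is the mirabolic subgroup. The restriction of the unitary representation $A_v$ to the mirabolic subgroup is induced from a generic character [JS]. Induction in stages therefore gives a unitary isomorphism

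$$\mathcal W_v\otimes I_v\cong L^2(U(\mathbb Q_v)\backslash G(\mathbb Q_v),\psi_U)$$

for a generic character $\psi_U$. This space contains every $\psi_U$-generic discrete series. For finite $v$ it also has nonzero $G(\mathbb Z_v)$-fixed vectors.

Following [KLS], take a prime $t\equiv1\bmod 2n$ unramified in $E$. By Chebotarev, take a prime $q\equiv1\bmod8$ that splits completely in $E$ and has order $2n$ modulo $t$. Let $\theta$ be a character of order $t$ of the multiplicative group of the unramified extension of $\mathbb Q_q$ of degree $2n$, with $\theta(q)=1$. For each Whittaker datum there is a generic supercuspidal representation with parameter $\mathrm{Ind}\,\theta\oplus\eta$ [KLS, Li]. There is likewise a generic discrete series of $G(\mathbb R)$ with the weights in (a).

Take $h_q$ and $h_\infty$ to be matrix coefficients of such representations, and take $h_p=1_{G(\mathbb Z_p)}$ for $p\nmid2q$. By the local isomorphism, we can choose them so that $h=\prod_{v\ne2}h_v$ satisfies

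$$(\mathcal W\otimes I)(h)\ne0.\tag{3.2}$$

The functions $\sum_x|\mathcal W(g)\Phi(x)|$ and $\mathcal E(g,\phi,0)$ have polynomial growth of order bounded in terms of $n$ alone. For the second, this holds because its cuspidal exponents are unitary [MW2, I.4]. The order of decay of $h_\infty$ tends to infinity with $M$ [Mi]. So all the integrals below converge absolutely for $M\ge M_0(n)$.

*A nonzero period.* Let $h_2$ be the normalized characteristic function of a small open subgroup fixing $\Phi_2$ and $\phi_2$. The Poincaré series of $hh_2$ is a cusp form. Its constituents have the chosen components at $q$ and $\infty$ and are unramified outside $2q$. Its integral against $\Theta_\Phi\mathcal E$ equals

$$\sum_{x\in\mathbb Q^n}\Phi_2(x)\Psi(x),\qquad \Psi=\int_{G(\mathbb A^{(2)})}h(g)\,\mathcal E(g,\phi,0)\,\mathcal W(g)\Phi^{(2)}\,dg,$$

where the superscript omits the place $2$.

Suppose this vanishes for all $\Phi$, all $\phi$ and all left translates of $h$. Shrinking the support of $\Phi_2$ to a point gives $\Psi(x)=0$ for each $x\in\mathbb Q^n$. Since $\mathbb Q$ is dense in $\mathbb A^{(2)}$, we get $\Psi=0$. Using the left translates, we obtain

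$$\int h(g)\,\langle\mathcal W(g)\Phi^{(2)},\Phi'\rangle\,\mathcal E(g_0g,\phi,0)\,dg=0\quad\text{for all }g_0,\Phi'.$$

The Weyl conjugates of the cuspidal datum $\otimes A_i$ are distinct. Taking the constant term and projecting to this datum therefore replaces $\mathcal E$ by $\phi$ in the last identity. This contradicts (3.2). So (3.1) is nonzero at $z=0$ for some $\sigma$ with the chosen local components.

*Conclusion.* This $\sigma$ is globally generic. Let $\tau$ be its transfer to $\mathrm{GL}_{2n+1}$, an isobaric sum of self-dual cuspidal representations [CKPS]. If $\tau$ were not cuspidal, it would contain a quadratic character, unramified outside $2$ and equal to $\eta$ at $q$. This is impossible because $q\equiv1\bmod8$. So $\tau$ is cuspidal and regular, and both $\tau$ and $\sigma$ are tempered.

The usual bounds for tempered Whittaker functions majorize the integrand of $Z_v$ on the diagonal torus by $|a_1\cdots a_n|^{\mathrm{Re}\,z+1/2}$, times powers of logarithms, times a rapidly decreasing function of $a_1/a_2,\dots,a_{n-1}/a_n,a_n$. Hence $Z_v$ is holomorphic at $0$. Also $L^S(1,A,\mathrm{Sym}^2)\neq0$ by Shahidi's theorem. Now (3.1) gives (c). ∎

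## 4. Tensor products

Let $f$ be non-CM. Write $S^n$ for the unitary cuspidal representation attached to $\mathrm{Sym}^nf$ [NT1].

**Proposition 4.1.** *Given $n\ge2$ and $M\ge k$, there is a number field $E$ such that $S^1\boxtimes\tau$ is automorphic and cuspidal for every $\tau$ as in Proposition 3.1.*

Put $N=2n+1$. In this section $F$ is totally real, and a *form* is a Hilbert newform $g$ of parallel weight $2$ and trivial central character. Its Galois representation $r_g$ has cyclotomic determinant. We use the following special cases of published theorems.

**(G1)** [BGGT, Theorem 4.2.1, with solvable base change and descent.] Let $r,r'$ be congruent $d$-dimensional $p$-adic representations of $G_F$. Assume both are regular algebraic, totally odd polarizable, and potentially diagonalizable above $p$. Suppose $p\ge2d+2$ and $\bar r|_{G_{F(\zeta_p)}}$ is irreducible. If $r$ is automorphic, so is $r'$. Fontaine–Laffaille representations, Barsotti–Tate representations [GK, Lemma 4.4.1], and their restrictions and tensor products are potentially diagonalizable.

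**(G2)** [Ge, BGG.] Let $p>5$. Let $\bar r$ be two-dimensional and modular, with cyclotomic determinant, and irreducible on $G_{F(\zeta_p)}$. Choose local lifts with cyclotomic determinant, Barsotti–Tate above $p$ and almost all unramified. Then some form lifts $\bar r$ and lies on the same local components.

**(G3)** [FKP, Theorem A.] Let $\bar r:G_F\to\mathrm{SO}_N(\overline{\mathbb F}_p)$ be odd and irreducible on $G_{F(\zeta_p)}$. Assume $p$ and $[F(\zeta_p):F]$ are large in terms of $N$. Choose local lifts at the ramified places, and de Rham lifts with regular weights above $p$. Then $\bar r$ has a geometric lift on the same local components, with Zariski-dense image in $\mathrm{SO}_N$.

**(G4)** [NT2, the functoriality lifting theorem for tensor products.] Let $p$ be any prime. Let $g,g'$ be non-CM forms with $\bar r_g\cong\bar r_{g'}$, whose projective residual image lies between $\mathrm{PSL}_2(\mathbb F_{p^a})$ and $\mathrm{PGL}_2(\mathbb F_{p^a})$, with $p^a$ sufficiently large in terms of $N$. Suppose that $g$ and $g'$ are twists of Steinberg at the same places, and are ordinary at the same places above $p$. Let $\tau'$ be regular algebraic, essentially self-dual and cuspidal on $\mathrm{GL}_N(\mathbb A_F)$, with Hodge–Tate weights $0,2,\dots,2N-2$. Suppose that $r_g\otimes r_{\tau'}$ and $r_{g'}\otimes r_{\tau'}$ are irreducible on every open subgroup. If one of these tensor products is automorphic, so is the other.

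*Proof of Proposition 4.1.* We connect $f$ to a CM form by congruences, as Dieulefait does (see [ADP]), using the good dihedral primes of [KW]. The middle of the chain comes from a connectedness argument. "Large" means large in terms of $N$, $M$ and all earlier choices.

**Step 1: the two ends.** Let $h$ be a CM elliptic curve over $\mathbb Q$ whose CM field ramifies at a prime not dividing the level of $f$. Take a large prime $t_0$. Choose a solvable totally real field $F$ over which the mod $t_0$ representations of $f$ and $h$:

- remain irreducible on $G_{F(\zeta_{t_0})}$ and have cyclotomic determinant;
- are unramified everywhere, and trivial at the places above $2$, $3$ and $t_0$.

Choose a nonempty set $R_0$ of places above $6$ with $|R_0|+[F:\mathbb Q]$ even. By (G2), $f$ and $h$ are congruent modulo $t_0$ to forms $f_0,h_0$ that are Steinberg at $R_0$ and unramified elsewhere. These forms are non-CM.

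Let $P_1$ consist of $2,3,5$ and the primes ramified in $F$. For $i=1,2$ we proceed as follows. Let $Q_i$ be the compositum of the quadratic extensions of $F$ unramified outside $P_i\cup\{\infty\}$. Take a large prime $t_i$ that splits completely in the coefficient fields of $f_{i-1}$ and $h_{i-1}$. By the large image theorem of Ribet and Dimitrov, both residual images are $\mathrm{GL}_2(\mathbb F_{t_i})$.

Let $Q'_i$ be the field cut out by the two projective representations and $\zeta_{t_i}$. By Goursat's lemma, its maximal abelian subextension is $F(\zeta_{t_i})$. This is totally ramified above $t_i$, so $Q_i\cap Q_i'=F$. Hence there is a place $\mathfrak q_i$, above a new prime $q_i$, that splits in $Q_i$ and whose Frobenius in $Q'_i$ is a complex conjugation.

The norm of $\mathfrak q_i$ is $-1$ modulo $t_i$, and both residual traces of its Frobenius vanish. So both residual representations have local lifts of inertial type $\theta_i\oplus\theta_i^{-1}$, for a fixed tame character $\theta_i$ of order $t_i$. By (G2) we obtain forms $f_i\equiv f_{i-1}$ and $h_i\equiv h_{i-1}$ modulo $t_i$, with this type at $\mathfrak q_i$ and unchanged types elsewhere. After the first round, put $P_2=P_1\cup\{t_1,q_1\}$.

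Let $\mathcal S$ be the finite set of forms that are unramified twists of Steinberg at $R_0$, have these types at $\mathfrak q_1,\mathfrak q_2$, and are unramified elsewhere. It contains $f_2$ and $h_2$.

**Step 2: every residual representation of every $g\in\mathcal S$ has the image required in (G4).** Let $p$ be the residue characteristic. Put $i=2$ if $p\in\{t_1,q_1\}$, and $i=1$ otherwise. The projective image of the decomposition group at $\mathfrak q_i$ is dihedral of order $2t_i$. By Dickson's classification there are two possibilities. Either the image is as required, with $p^a\ge t_i-1$, or $\bar r_g$ is induced from a quadratic extension in which $\mathfrak q_i$ does not split.

In the second case, let $\kappa$ be the character of that extension. Inertia at a place $\mathfrak q_j\nmid p$ has odd order, so $\kappa$ is unramified outside $R_0$, $p$ and $\infty$. If $p\in P_i$, this contradicts the choice of $\mathfrak q_i$.

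Otherwise $i=1$, and $p>5$ is unramified in $F$. The image has order prime to $p$, so $\kappa$ is unramified at $R_0$. Let $v\ne\mathfrak q_2$ be a place above $p$, of residue degree $d$. By Raynaud's theorem, the ratio of the two inertial characters at $v$ is a fundamental character of level $2d$ raised to a power $\sum_{j<2d}\pm p^j$. This ratio has order greater than $2$, because

$$0<2\Bigl|\sum_{j<2d}\pm p^j\Bigr|<p^{2d}-1.$$

So inertia lies in the rotation subgroup of the dihedral image, and $\kappa$ is unramified at $v$. Thus $\kappa$ is unramified outside $\mathfrak q_2$ and $\infty$.

Since $\mathfrak q_1$ splits in $Q_1$, we can write $\mathfrak q_1\mathfrak a^2=(\alpha)$ with $\alpha$ totally positive. Since $F(\sqrt\alpha)\subset Q_2$, the element $\alpha$ is a square at $\mathfrak q_2$. The product formula gives $\kappa(\mathfrak q_1)=1$, a contradiction.

**Step 3: $\mathcal S$ is connected by congruences.** This is an analogue of Mazur's connectedness theorem for Hecke algebras. Let $D$ be the totally definite quaternion algebra ramified at $R=R_0\cup\{\mathfrak q_1,\mathfrak q_2\}$. View $\theta=\theta_1\theta_2$ as a character of the units of a completed maximal order. By Jacquet–Langlands, $\mathcal S$ indexes an eigenbasis of the $\theta$-equivariant functions on $D^\times\backslash D_f^\times/\mathbb A_{F,f}^\times$.

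The stabilizers have order prime to the large primes $t_1,t_2$. So this space has an orthogonal basis $\delta_x$ indexed by double cosets, in which the entries of the Hecke operators are sums of values of $\theta$. Let $\mathcal O$ be the ring of integers of a large number field, and let $\mathbb T=\mathcal O[T_v:v\notin R]$.

Let $e\in\mathbb T$ be a nonzero idempotent. Under every embedding of $\mathcal O$ in $\mathbb C$ the $T_v$ are self-adjoint, so $e$ is an orthogonal projection. Its diagonal entries are therefore algebraic integers with all conjugates in $[0,1]$. Hence they are $0$ or $1$, and $e$ is diagonal.

Fix a place $v_0\mid5$. An entry of $T_{v_0}$ joining two adjacent double cosets is a nonempty sum of fewer than $\min(t_1,t_2)$ roots of unity of order dividing $t_1t_2$. Such a sum is nonzero [LL]. Since $e$ commutes with $T_{v_0}$, it is constant on the components of the $v_0$-Hecke graph. By strong approximation, $e$ is multiplication by $\sum c_\kappa\,\kappa\circ\mathrm{Nrd}$, where $\kappa$ runs over characters of order at most $2$ of the narrow class group.

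Apply $e$ to an eigenform that it fixes. The twists of a non-CM eigenform are linearly independent, so $c_\kappa=0$ for $\kappa\ne1$. Thus $e=1$, and $\mathrm{Spec}\,\mathbb T$ is connected.

Therefore $h_2$ and $f_2$ are joined by a chain in $\mathcal S$ whose neighbours are congruent modulo some prime above some $p$. These congruences include the eigenvalues of $T_v$ for $v\mid p$, $v\notin R$, so neighbours are ordinary at the same such places. At the places of $R$ above $p$, ordinarity is determined by the type. Each link thus satisfies the conditions on $g,g'$ in (G4).

**Step 4: propagation.** Let $E/\mathbb Q$ be Galois and contain $F(\zeta_{8t_0t_1t_2})$, together with the fields cut out by the residual representations of Step 1. Let $\tau$ be as in Proposition 3.1, with $r_\tau$ normalized to be self-dual, and let $p\in\{t_0,t_1,t_2\}$.

At $q$, the representation $\bar r_\tau$ has irreducible constituents of dimensions $2n$ and $1$. If it were globally reducible, it would contain a quadratic character unramified outside $2p$ and nontrivial at $q$. This is impossible because $q\equiv1\bmod 8p$. By Clifford theory, $\bar r_\tau$ remains irreducible on $G_E$, which contains a decomposition group at $q$. So its tensor product with each mod $p$ representation of Step 1 is irreducible on $G_{F(\zeta_p)}$.

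The representation $r_h\otimes r_\tau$ is automorphic, by automorphic induction. Three applications of (G1) show that $r_{h_2}\otimes r_\tau$ is automorphic.

Now take $p=t_2$. Choose a solvable totally real extension $F'/F$ over which $\bar r_\tau$ and the mod $p$ cyclotomic character are trivial at the places above $p$. Choose it linearly disjoint from the field cut out by $\zeta_p$ and all residual representations used so far, including those of Step 3. The representation $r_\tau$ is odd [Ta]. Apply (G3), with the local lifts $\bigoplus_{|j|\le n}\mathrm{cyc}^{2j}$ above $p$ and the restrictions of $r_\tau$ elsewhere. The resulting lift $r'$ is potentially diagonalizable, hence automorphic by (G1).

By (G1) again, $r_{h_2}\otimes r'$ is automorphic. For $g\in\mathcal S$, Goursat's lemma shows that $r_g\otimes r'$ is irreducible on every open subgroup. Apply (G4) along the chain of Step 3, with a Tate twist of $r'$. It shows that $r_{f_2}\otimes r'$ is automorphic.

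By (G1) and descent, $r_{f_2}\otimes r_\tau$ is automorphic over $F$. Three more applications of (G1) and solvable descent give the automorphy of $r_f\otimes r_\tau$ over $\mathbb Q$. It is cuspidal because this representation is irreducible. ∎

**Test representations.** Fix a finite list of tempered isobaric representations $X$ over $K$. Let $N$ be large and odd, let $M$ be large in terms of $N$, and let $x\in\frac12\mathbb Z$. Choose a Hecke character $\mu$ of weight $x+M(N-1)/2$. Apply Propositions 3.1 and 4.1 to the constituents of the $\mathrm{AI}(X\otimes\mu)$. We obtain a regular cuspidal $T=(\tau\otimes\xi)_K\otimes\mu$ such that:

- the weights of $T$ are $x+M\cdot\{0,\dots,N-1\}$;
- $L(\frac12,T\times X)\ne0$ for every $X$ in the list;
- $S^1_K\boxtimes T$ is automorphic and regular.

We call $T$ a **test** for the list. Similarly, for any finite list over $\mathbb Q$ there are tests $\tau\otimes\chi$ with weights $M\cdot\{-n,\dots,n\}$ and either sign.

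## 5. Periods of two Eisenstein classes

Call $\Pi=\mathrm{Ind}(\Pi_1\otimes\dots\otimes\Pi_r)$ on $\mathrm{GL}_n(\mathbb A_F)$ **standard** if:

- each **block** $\Pi_i$ is a regular cuspidal representation twisted by $|\det|^{e_i}$, where $e_1\ge\dots\ge e_r$, and the untwisted blocks are distinct;
- $\Pi_\infty$ has the infinitesimal character of an algebraic representation $V^\vee$;
- its parameter restricts on $\mathbb C^\times$ to $\bigoplus z^{a_j}\bar z^{b_j}$, with $a_1>\dots>a_n$ and $b_1<\dots<b_n$.

Over $\mathbb Q$ we allow one exception for even $n$. Two blocks may be characters whose real components induce a representation of $\mathrm{GL}_2(\mathbb R)$ containing a discrete series. The last condition is then imposed with the parameter of that discrete series in their place, and it must occupy the two middle positions.

In all cases, the generic irreducible submodule $\Pi^{\rm gen}_\infty$ of $\Pi_\infty$ is cohomological. Its lowest degree is $b(n)=\lfloor n^2/4\rfloor$ over $\mathbb Q$, and $b(n)=n(n-1)/2$ over $K$ [JLS, §1.1].

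The Eisenstein series of $\Pi$ are holomorphic at the given point, since the blocks are distinct [MW1]. Their Whittaker coefficient is nonzero, since the values $L^S(1,\Pi_i\times\Pi_j^\vee)$ for $i<j$ are finite. Scale the Eisenstein map so that this coefficient is the product of a fixed Whittaker functional on $\Pi_\infty^{\rm gen}$ and a $\overline{\mathbb Q}$-rational one on $\Pi_f$.

Fix a class $\alpha$ of degree $b(n)$ in the cohomology of $\Pi_\infty^{\rm gen}\otimes V$ that is an eigenvector for $\pi_0(\mathrm{GL}_n(F_\infty))$. Each $\phi\in\Pi_f$ then defines a closed form $\Omega(\phi)$ on the locally symmetric space $X_n$.

**Lemma 5.1.** *There is $p(\Pi)\in\mathbb C^\times$ such that $[\Omega(\phi)]\in p(\Pi)\,H^{b(n)}(X_n,V_{\overline{\mathbb Q}})$ for all $\overline{\mathbb Q}$-rational $\phi$.*

*Proof.* By [Fr, FS, JS], the generalized $\Pi$-eigenspace in cohomology is the cohomology of the space spanned by the derivatives of these Eisenstein series. The identity component of the constant term identifies that space with the representation induced from $\bigotimes\Pi_i\otimes\mathrm{Sym}(\mathfrak a^*)$. Here $\mathfrak a$ is the Lie algebra of the split centre of the Levi subgroup, modulo the centre.

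By [BW, III.3.3], the cohomology is $\Pi_f$ tensored with the cuspidal cohomology of the blocks, shifted by the length of a unique Kostant representative. This length counts, at each embedding of $F$, the pairs of entries of the infinitesimal character in which the entry from the earlier block is larger.

By the ordering of the $a_j$ and $b_j$, two blocks of sizes $n_i,n_j$ contribute $n_in_j$ over $K$ and $n_in_j/2$ over $\mathbb Q$. The two exceptional characters contribute $1$. Adding $\sum b(n_i)$ gives $b(n)$. So in degree $b(n)$ every block is in its lowest degree, and each sign eigenspace is $\Pi_f$ or $0$.

Each local component of $\Pi_f$ is a standard module, so $\mathrm{End}(\Pi_f)=\mathbb C$. The space of equivariant maps from $\Pi_f$ to the sign eigenspace therefore has dimension at most one. It is stable under $\mathrm{Aut}(\mathbb C/\overline{\mathbb Q})$, so it is spanned by a rational map. ∎

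Now let $\Pi$ and $\Sigma$ be standard on $G=\mathrm{GL}_{n+1}$ and $H=\mathrm{GL}_n$. Assume that the infinitesimal characters of $\Pi$ and $\Sigma^\vee$ interlace at each embedding of $F$, so that the coefficient systems have an $H$-invariant pairing. Assume also that $L(\frac12,\Pi_\infty^{\rm gen}\times\Sigma_\infty^{\rm gen})$ is finite.

Jin, Liu and Sun [JLS] prove that the archimedean modular symbol is nonzero for any generic cohomological pair with such a pairing. This symbol is the pairing of lowest-degree classes given by the local Rankin–Selberg integral at $\frac12$. Choose eigenclasses on which it is nonzero, and use them to define $p(\Pi)$ and $p(\Sigma)$.

Write $\mathrm{supp}$ for supercuspidal support. We impose the following condition.

**(NR)** There are finite places $v\ne v'$ such that, for every block $\Pi_i$,

$$\mathrm{supp}(\Pi_{i,v}|\cdot|^{1/2})\not\subset\mathrm{supp}(\Sigma_v^\vee),\qquad\mathrm{supp}(\Pi_{i,v'}|\cdot|^{-1/2})\not\subset\mathrm{supp}(\Sigma_{v'}^\vee).$$

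**Proposition 5.2.** *Under these assumptions, $L(\frac12,\Pi\times\Sigma)\in\overline{\mathbb Q}\cdot c\,p(\Pi)p(\Sigma)$, where $c\ne0$ depends only on the archimedean choices.*

*Proof.* **Step 1: test vectors.** For $1\le j\le n$, let $P_j$ be the stabilizer of $\langle \mathbf e_1,\dots,\mathbf e_j\rangle$. Let $J_j$ be the direct summand of the normalized Jacquet module of $\Pi_v$ along $P_j$ on which $\mathrm{GL}_j$ has the support of a sum of blocks. Global constant terms along $P_j$ factor through $J_j$. Define

$$\Pi_v^\circ=\{\phi:\ h\phi\text{ maps to }0\text{ in }J_j\text{ for all }h\in H(F_v)\text{ and all }j\}.$$

This subspace is $\overline{\mathbb Q}$-rational.

The quotient $\Pi_v/\Pi_v^\circ$ embeds in a sum of representations of $H(F_v)$ induced from the $J_j$. On $\mathrm{GL}_j$, the square roots of the modulus characters of $P_j$ and $P_j\cap H$ differ by $|\det|^{1/2}$. So the support of each irreducible subquotient contains $\mathrm{supp}(\Pi_{i,v}|\cdot|^{1/2})$ for some $i$. By (NR), the quotient has no invariant pairing with $\Sigma_v$.

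Define $\Pi_{v'}^\circ$ in the same way using the opposite parabolic subgroups. The shift is then $|\det|^{-1/2}$, and the same conclusion holds.

At each finite place, the local Rankin–Selberg integral divided by its L-factor gives a nonzero invariant pairing at $\frac12$ [JPSS]. It is $\overline{\mathbb Q}$-rational, because on rational vectors it is a Laurent polynomial with algebraic coefficients. By the above, it is nonzero on $\Pi_v^\circ$ and on $\Pi_{v'}^\circ$. Choose rational pure tensors $\phi\in\Pi_f$ and $\phi'\in\Sigma_f$, with $\phi_v\in\Pi_v^\circ$ and $\phi_{v'}\in\Pi^\circ_{v'}$, on which all these local pairings are nonzero.

**Step 2: a relative class.** Work at a neat level. The codimension-one faces of the Borel–Serre compactification $\bar X$ of $X_{n+1}$ are represented by pairs $(W,g)$, where $W\subset F^{n+1}$ is a proper nonzero subspace and $g\in G(\mathbb A_f)$. Let $\mathcal B$ be the union of the closed faces that have a representative with

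$$g_v^{-1}W_v\subset F_v^n\qquad\text{or}\qquad \mathbf e_{n+1}\in g_{v'}^{-1}W_{v'}.$$

Let $y_i$ be local defining functions for the faces. Consider the forms on $X_{n+1}$ for which every derivative satisfies the following two bounds near the boundary, for some $C$:

- it is $O(\prod y_j^{-C})$;
- it is $O(y_i^m\prod y_j^{-C})$ for every $m$, whenever the face $y_i=0$ is in $\mathcal B$.

These form a complex of fine sheaves on $\bar X$. At a point of $\mathcal B$, integration from $y_i=0$ is a contracting homotopy. Elsewhere the usual Poincaré lemma applies. So this complex computes $H^*(\bar X,\mathcal B;V)$, as does its subcomplex of forms vanishing near $\mathcal B$.

By Step 1, the constant terms of $\Omega(\phi)$ vanish along the faces in $\mathcal B$. By [MW2, I.2.10], $\Omega(\phi)$ belongs to this complex.

Let $Y$ be the quotient of $H(F)\backslash H(\mathbb A)$ by the connected maximal compact subgroup and the level. It has dimension $b(n+1)+b(n)$ and maps to both $X_{n+1}$ and $X_n$.

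Every form in our complex decreases rapidly on $Y$. To see this, take $h$ in a Siegel set of $H$, with diagonal part $(d_1,\dots,d_n)$, and insert $1$ in its place among the $d_i$. Then $\mathrm{diag}(h,1)$ lies in a Siegel set for the corresponding Borel subgroup of $G$. The largest simple root is bounded below by a constant times a fixed positive power of $\|h\|$. The subspace attached to this root either lies in $F^n$ or contains $\mathbf e_{n+1}$, so its face is in $\mathcal B$. This gives the decay. It also shows that forms vanishing near $\mathcal B$ have compact support on $Y$.

Integration over $Y$ therefore defines a pairing of $H^{b(n+1)}(\bar X,\mathcal B)$ with $H^{b(n)}(X_n)$. It equals the topological cup product pairing, and so is $\overline{\mathbb Q}$-rational.

**Step 3: unfolding.** The mirabolic subgroup at $v$ lies in $P_j(F_v)H(F_v)$ for every $j$. So the degenerate terms vanish in the Fourier expansion of our Eisenstein series along the mirabolic subgroup. The Rankin–Selberg integral converges for all $s$ by Step 2, and it unfolds as for a cusp form. Hence

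$$\int_Y\Omega(\phi)\wedge\Omega(\phi')\in\overline{\mathbb Q}^\times\cdot c^{-1}L(\tfrac12,\Pi\times\Sigma),\tag{5.1}$$

where $c^{-1}$ is the nonzero archimedean factor.

**Step 4: rationality.** Localize all cohomology groups at the Hecke eigenvalues of $\Pi$ away from $v$, $v'$ and the level. Pass to the limit over the levels at $v$ and $v'$. We claim that the image of $H^*(\mathcal B)_\Pi$ pairs to zero with the classes $[\Omega(\phi')]$.

Cover $\mathcal B$ by the closed sets obtained by fixing $\dim W$ and one of the two defining conditions. An intersection of these sets is a union of faces of one parabolic type $Q$. Its cohomology is obtained from a module induced from $Q$, by restricting sections to a closed subset of the flag varieties at $v$ and $v'$. After localization, the inducing module has cuspidal support given by a distribution of the blocks of $\Pi$ among the Levi factors [Fr, JS].

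Suppose one of the conditions is that the $j$-dimensional member of the flag lies in $F_v^n$. Then the closed subset fibres over $(P_j\cap H)(F_v)\backslash H(F_v)$. So the cohomology is parabolically induced as an $H(F_v)$-module. As in Step 1, the support of each irreducible subquotient contains some $\mathrm{supp}(\Pi_{i,v}|\cdot|^{1/2})$. A condition at $v'$ gives the same statement with $|\cdot|^{-1/2}$.

By Mayer–Vietoris and (NR), $H^*(\mathcal B)_\Pi$ has no $H(F_v)\times H(F_{v'})$-invariant pairing with $\Sigma_v\otimes\Sigma_{v'}$. This proves the claim.

By Lemma 5.1, the relative class of $\Omega(\phi)/p(\Pi)$ has rational image in $H^*(\bar X)_\Pi$. So it differs from a rational relative class by an element coming from $H^*(\mathcal B)_\Pi$. By the claim, the left side of (5.1) lies in $\overline{\mathbb Q}\,p(\Pi)p(\Sigma)$. ∎

## 6. Proof of Theorem B

We prove the following supplement at the same time.

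**Supplement.** *Let $F=\mathbb Q$, $s=\frac12$, and let $\dim A$ be odd. Let $m\ge1$, and let $\chi_1,\chi_2$ be Dirichlet characters with $\chi_1\chi_2\ne1$ and $\chi_i(-1)=(-1)^m\mathrm{sgn}(A)$. Regard*

$$\mathrm{Eis}=\chi_1|\cdot|^{m-1/2}\boxplus\chi_2^{-1}|\cdot|^{1/2-m}$$

*as having weights $\pm(m-\frac12)$, with the discrete series of weight $2m$ as its archimedean component. Then Theorem B also holds for $B=\mathrm{Eis}\boxplus B_1$, provided all nonzero weights of $A$ and $B_1$ have absolute value at least $m$.*

We enlarge both sides until they interlace. On the real line, colour the weights of $A$ red and the negatives of the weights of $B$ blue. Over $\mathbb Q$, perform each operation below symmetrically about $0$, using automorphic inductions from $K$. This is possible because $0$ is already coloured.

1. Between any two adjacent blue points, insert a red point at distance at least $s$ from both. The spacing condition permits this. Realize it as an extreme weight of a test for $B$ and $B'$. Take $M$ so large that the other weights of the test are far from each other and from all earlier points, and colour them red. Let $C$ be the sum of these tests.

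2. In the same way, separate any two adjacent red points by a blue point, using tests for $A$, $A'$ and $C$. Their remaining points are blue and far from all earlier points. Let $D$ be the sum of these tests.

3. Now any two adjacent points of the same colour are blue and very far apart. Insert a red point near the middle of each such gap, and far beyond each blue end. Realize these points by Hecke characters, with sum $C_1$.

Fix in advance an integer $e\ge1$, with $e>m+1$ in the supplement. The distances in step 3 may be assumed to exceed $e+s$. Put

$$\Pi=C_1|\cdot|^e\boxplus A\boxplus C,\qquad\Sigma=(B\boxplus D)|\cdot|^{s-1/2}.$$

Define $\Pi'$ and $\Sigma'$ using $A'$ and $B'$. The use of a shift such as $|\cdot|^e$ to force non-vanishing follows [Ma, Ch].

The colours alternate and both ends are red, so $\dim\Pi=\dim\Sigma+1$. The shifts preserve the order of the points at both embeddings. After twisting $\Pi$ by $|\cdot|^{1/2}$ and $\Sigma$ by $|\cdot|^{-1/2}$ if necessary, these representations are standard and interlace. The archimedean L-factor is finite because the total exponents are nonnegative.

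We check (NR) at places where everything is unramified. By temperedness, it follows from the absolute values of the Satake parameters, except in two cases.

- **The case $s=1$.** It suffices to find $v'$ at which no Satake parameter of $(A\boxplus C)\times(B\boxplus D)$ equals $1$. The associated $p$-adic representation has nonzero Hodge–Tate weights $x+y$. By Sen's theorem, the Hodge–Tate cocharacter lies in the Zariski closure of its image. So $\det(1-g)$ is not identically zero on the image, and Chebotarev provides $v'$.

- **The supplement with $m=1$.** Only one Satake parameter of $\Sigma$ has each of the exponents $\pm\frac12$. So only a one-dimensional summand $\chi_0$ of $A$ or $A'$ could violate (NR). But $\chi_0\chi_1$ and $\chi_0\chi_2^{-1}$ are odd, so there are infinitely many primes at which both are nontrivial.

All factors of $L(\frac12,\Pi\times\Sigma)$ that involve $C$, $C_1$ or $D$ are finite and nonzero. For $C$ and $D$ this follows from the choice of tests, or from $s\ge1$. For $C_1$ it follows from absolute convergence. In the supplement, $L(m,C\otimes\chi_1)\ne0$ automatically. Also $L(1-m,C\otimes\chi_2^{-1})\ne0$ by the functional equation, since the weights of $C$ have absolute value at least $m$. The same holds for the other three pairs.

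Proposition 5.2 now gives

$$L(\tfrac12,\Pi\times\Sigma)\,L(\tfrac12,\Pi'\times\Sigma')\sim L(\tfrac12,\Pi\times\Sigma')\,L(\tfrac12,\Pi'\times\Sigma).$$

Every factor involving $C$, $C_1$ or $D$ cancels, and Theorem B remains. ∎

## 7. Proof of Theorem A

Put $w=(k-1)/2$. The weights of $S^n$ are $nw,(n-2)w,\dots,-nw$, and the point $m$ of Theorem A corresponds to $s=m-nw$. Let $\pi\varpi$ be a period of an elliptic curve over $\overline{\mathbb Q}$ with CM by $K$. We use three classical facts.

- **Damerell's theorem.** If $\mu$ is a Hecke character of weight $x\ne0$, then its critical values satisfy $L(s,\mu)\in\overline{\mathbb Q}\,\pi^{s+|x|}\varpi^{2|x|}$.

- **Non-vanishing for Hecke characters.** Finitely many central critical values of Hecke L-functions can be made simultaneously nonzero by one finite-order twist. Indeed, at a split prime the corresponding branches of Katz's $p$-adic L-function [Ka] are nonzero, since they interpolate non-central values. Their product cannot vanish at all finite-order characters.

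- **Shimura [Sh] and Rohrlich [Ro].** If $\mu$ has weight $x$, the critical values of $L(s,S^1_K\otimes\mu)$ are algebraic multiples of $\pi^{2s+2w}u^+u^-$ when $|x|<w$, and of $\pi^{2s+2|x|}\varpi^{4|x|}$ when $|x|>w$. Some finite-order twist makes such a value nonzero. Over $\mathbb Q$, a critical value of $S^1$ has a nonzero twist of either parity.

A **model** of $S^n$ is a regular representation $A^0$ with the same archimedean component, of the following kind. Over $K$ it is a sum of Hecke characters. Over $\mathbb Q$ it is a sum of automorphic inductions of Hecke characters, together with one Dirichlet character $\chi_0$ when $n=2l$. In that case $\chi_0(-1)=(-1)^{l(k-1)}$.

Multiplying Damerell's formulas, and Euler's formula for $\chi_0\chi$, shows that $L(s,A^0\otimes\chi)$ satisfies Theorem A with both $u^\pm$ replaced by $\varpi^{2w}$. This settles the case of CM forms, taking $K$ to be the CM field.

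Now let $f$ be non-CM, and put $r^\pm=u^\pm/\varpi^{2w}$ and $\rho=r^+r^-$. We may assume $L(s,S^n\otimes\chi)\ne0$, and we choose a model with nonzero value. We must prove

$$\frac{L(s,S^n\otimes\chi)}{L(s,A^0\otimes\chi)}\sim\begin{cases}\rho^{l(l+1)/2}(r^\varepsilon)^{l+1},&n=2l+1,\\ \rho^{l(l+1)/2},&n=2l.\end{cases}\tag{7.1}$$

The two L-functions have the same gamma factors and algebraic root numbers. The functional equation replaces $(s,\chi)$ by $(1-s,\chi^{-1}\omega^{-n})$, which preserves $\varepsilon$ for odd $n$. So we may assume $s\ge\frac12$.

### Reduction to tests

Fix $s\in\frac12\mathbb Z$ with $\frac12\le s\le w$. For $B$ such that $(S^n,B)$ is admissible at $s$, define

$$R_n(B)=\frac{L(s,S^n\times B)}{L(s,A^0\times B)}\in\mathbb C^\times/\overline{\mathbb Q}^\times$$

whenever both values are nonzero.

Over $K$ this does not depend on the model. Indeed, let $\lambda,\lambda'$ be Hecke characters of the same weight. Apply Theorem B to $\lambda,\lambda',B$ and a sum $B'$ of Hecke characters chosen to have nonzero values. Damerell's theorem then gives $L(s,\lambda\times B)\sim L(s,\lambda'\times B)$. By automorphic induction, the same independence holds over $\mathbb Q$ for odd $n$.

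From now on, tests are chosen for a list large enough that all the finitely many L-values we use are nonzero.

Let $B$ be over $K$, and let $a$ be a large odd integer. For each weight $x$ of $B$, choose tests $T_x,T'_x,T''_x$ with weights

$$x+M_x\{0,\dots,2a\},\qquad x+M_x\{1,\dots,a\},\qquad x+M_x\{a+1,\dots,2a\},$$

where the $M_x$ are large and increase rapidly. The representations $B\boxplus\boxplus_x(T'_x\boxplus T''_x)$ and $\boxplus_xT_x$ are regular and have the same weights. Theorem B gives

$$R_n(B)=\prod_x\frac{R_n(T_x)}{R_n(T'_x)\,R_n(T''_x)}.\tag{7.2}$$

In particular, $R_n(B)$ depends only on the weights of $B$.

Over $\mathbb Q$, if $n$ and $\dim B$ are even, the same formula holds with $x$ running over the positive weights. One uses the automorphic inductions of the tests and the identity $L(s,A\times\mathrm{AI}\,T)=L(s,A_K\times T)$. By the supplement, this includes $B=\mathrm{Eis}$.

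### Values over $K$

Put $c_n(x)=\rho^{j(n+1-j)}$, where $j$ is the number of weights $y$ of $S^n$ with $x+y>0$. We claim that

$$R_n(B)=\prod_{x\text{ a weight of }B}c_n(x).\tag{7.3}$$

For $n=0$ this is trivial. For $n=1$ we may take $B$ to be a sum of Hecke characters, and the claim follows from the three classical facts.

Assume (7.3) up to $n$. By (7.2) it suffices to prove it for $n+1$ and a test $T$. Let $\boxplus\lambda$ be a model of $S^n$. Its product with a model of $S^1$ is the sum of models of $S^{n+1}$ and $S^{n-1}$. The Clebsch–Gordan rule and the automorphy of $S^1\boxtimes T$ give

$$R_{n+1}(T)\,R_{n-1}(T\otimes\omega)=R_n(S^1\boxtimes T)\prod_\lambda R_1(T\otimes\lambda).$$

All these pairs are admissible, because $s\le w$. It remains to check that

$$c_{n+1}(x)\,c_{n-1}(x)=c_n(x+w)\,c_n(x-w)\prod_{y\text{ a weight of }S^n}c_1(x+y).$$

Let $j$ be the count defining $c_{n+1}(x)$. If $j=0$ or $j=n+2$, both sides are $1$. Otherwise the identity of exponents is

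$$j(n+2-j)+(j-1)(n+1-j)=j(n+1-j)+(j-1)(n+2-j)+1,$$

which holds. This proves (7.3). Combining it with (7.2) over $\mathbb Q$ gives

$$R_{2l}(B)=\prod_{x>0}c_{2l}(x)\qquad\text{for }B\text{ of even dimension over }\mathbb Q.\tag{7.4}$$

Note that $c_{2l}(x)=\rho^{l(l+1)}$ for $0<x<2w$, and that $c_n(x)=1$ for $|x|>nw$.

### Even powers

Let $n=2l$. The critical points to the right of the centre are the integers $1\le s_0\le2w$ with $\chi(-1)=(-1)^{s_0}\mathrm{sgn}(S^n)$. Write $Q(\chi)$ for the class of the left side of (7.1) at $s_0$. It is independent of the model, by the formulas of Damerell and Euler.

Let $\chi_1,\chi_2$ have this parity, with $\chi_1\chi_2\ne1$. Apply (7.4) at $s=\frac12$ to $B=\mathrm{Eis}$, taking $m=s_0$ in the supplement. The functional equation gives

$$Q(\chi_1)\,Q(\chi_2\omega^{-n})=c_{2l}(s_0-\tfrac12)=\rho^{l(l+1)}.$$

Choose $\chi_2$ highly ramified at a new prime. Taking $\chi_1=\chi_2\omega^{-n}$ gives $Q(\chi_2\omega^{-n})=\rho^{l(l+1)/2}$, since $\mathbb C^\times/\overline{\mathbb Q}^\times$ is torsion-free. Taking $\chi_1=\chi$ then gives $Q(\chi)=\rho^{l(l+1)/2}$. This is (7.1).

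### Odd powers

Let $n=2l+1$. The critical points $s\ge\frac12$ satisfy $s\le w$ and $s+w\in\mathbb Z$. For $B$ of odd dimension over $\mathbb Q$, put $\varepsilon_n(B)=(-1)^{s+nw}\mathrm{sgn}(B)$. Then $\varepsilon_n(\chi)=\varepsilon$.

Let $T$ be a test over $\mathbb Q$ with weights $M\{-a,\dots,a\}$, where $a$ is odd. Let $T'$ be a test over $K$ with weights $M\{1,\dots,a\}$. If $\chi(-1)=\mathrm{sgn}(T)$, then $T$ and $\chi\boxplus\mathrm{AI}\,T'$ have the same archimedean component. Also $R_n(T')=1$ by (7.3). So Theorem B gives

$$R_n(\chi)=R_n(T)\tag{7.5}$$

whenever the left side is defined. For $n=1$, nonzero twists of both parities exist. Hence $R_1(T)=r^{\varepsilon_1(T)}$.

Let $\chi_0\boxplus\boxplus_{i=1}^l\mathrm{AI}\,\lambda_i$ be a model of $S^{2l}$, with $\lambda_i$ of weight $2iw$. As before, the Clebsch–Gordan rule gives

$$R_{2l+1}(T)\,R_{2l-1}(T\otimes\omega)=R_{2l}(S^1\boxtimes T)\;R_1(T\otimes\chi_0)\prod_{i=1}^lR_1(T_K\otimes\lambda_i).$$

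The last product is $1$ by (7.3). The only positive weight of $S^1\boxtimes T$ that is not large is $w$, so $R_{2l}(S^1\boxtimes T)=\rho^{l(l+1)}$ by (7.4).

Put $\varepsilon=\varepsilon_{2l+1}(T)$. Since $\omega(-1)=(-1)^k$ and $\chi_0(-1)=(-1)^{l(k-1)}$, we have $\varepsilon_{2l-1}(T\otimes\omega)=-\varepsilon$ and $\varepsilon_1(T\otimes\chi_0)=\varepsilon$. By induction on $l$,

$$R_{2l+1}(T)=\frac{\rho^{l(l+1)}\,r^\varepsilon}{\rho^{l(l-1)/2}\,(r^{-\varepsilon})^{l}}=\rho^{l(l+1)/2}\,(r^\varepsilon)^{l+1}.$$

With (7.5) this proves (7.1), and completes the proof of Theorem A. The corollary is the case $k=2$, where $\pi u^-\sim\Omega_+$ and $\pi u^+\sim\Omega_-$. ∎
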